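# Asymptotic completeness for relativistic atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dollard channel wave operators exist and are complete for $N$ electrons with kinetic energy $\sqrt{p^2+1}$, Coulomb repulsion, and Coulomb attraction to fixed nuclei. The number $N$ is arbitrary, every subcritical nuclear charge is allowed, and the energy is unrestricted. Nothing is assumed about thresholds or the decay of eigenfunctions. It follows that the singular continuous spectrum is empty and that the scattering operator is unitary. The established proofs of many-body completeness depend on Galilean invariance. Our substitute is a family of observables, linear in the momenta, whose monotonicity comes from the convexity of the kinetic energy.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Completeness for the relativistic $N$-body problem. Appendix A. Functions of first order observables. Appendix B. A maximal velocity bound.

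## 1. Introduction

This paper concerns the completeness problem for many-body Hamiltonians with non-quadratic kinetic energy, known as the dispersive problem.

For quadratic kinetic energy, completeness of Coulomb systems is due to Enss [En] for three particles, and to Dereziński [De2] and Sigal and Soffer [SS] in general. Skibsted [Sk1, Sk2] developed a stationary version, which for three particles gives a Parseval formula at each non-threshold energy. These arguments do not extend to relativistic kinetic energy. We prove completeness in that case for atoms and molecules with fixed nuclei.

### 1.1. Relativistic atomic model, results

In units where $\hbar$, the speed of light and the electron mass equal one, the Hamiltonian is

$$H=\sum_{j=1}^N\big(\omega(p_j)+V(x_j)\big)+\sum_{i<j}w(x_i-x_j)\quad\text{on }L^2(\mathbb R^{3N}),\tag{1.1}$$

where

$$\omega(p)=\sqrt{1+p^2},\qquad w(x)=\frac{\alpha}{|x|},\qquad V(x)=-\sum_l\frac{\alpha Z_l}{|x-R_l|}.$$

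Here $\alpha>0$, there are finitely many nuclei at distinct positions $R_l$, and $0<\alpha Z_l<2/\pi$. For larger charges the energy is unbounded below [He]. The operator $H$ is defined by its quadratic form. This is the standard pseudo-relativistic model, see [LY]. We put $\nu=\alpha\sum_lZ_l$, and $v(p)=p/\omega(p)$ denotes the velocity.

For $A\subseteq\{1,\dots,N\}$ let $F$ be the complement, and let $H_A$ be the operator (1.1) for the electrons in $A$, with $H_\emptyset=0$ on $\mathbb C$. Fix an orthonormal basis of eigenvectors for the pure point subspace of each $H_A$. A *channel* is a triple $\beta=(A,\lambda^\beta,\varphi^\beta)$, where $F\ne\emptyset$ and $\varphi^\beta$ is a basis vector with eigenvalue $\lambda^\beta$.

The Dollard phase [Do] of the outgoing electrons is

$$S_F(t,p)=t\sum_{j\in F}\omega(p_j)+\operatorname{sgn}(t)\log|t|\;\mathcal V_F\big((v(p_j))_{j\in F}\big),$$

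$$\mathcal V_F(u)=\sum_{j\in F}\frac{\alpha|A|-\nu}{|u_j|}+\sum_{i<j,\ i,j\in F}\frac{\alpha}{|u_i-u_j|}.$$

The channel wave operators are

$$W_\beta^\pm g=\lim_{t\to\pm\infty}e^{itH}\Big(\varphi^\beta\otimes e^{-i(S_F(t,p)+\lambda^\beta t)}g\Big),\qquad g\in L^2(\mathbb R^{3|F|}).\tag{1.2}$$

**Theorem 1.1.** *For every $N$ the limits (1.2) exist and are isometries. For either sign there is an orthogonal decomposition*

$$L^2(\mathbb R^{3N})=\mathcal H_{\rm pp}(H)\oplus\bigoplus_\beta\operatorname{Ran}W_\beta^\pm .$$

The operator $W_\beta^\pm$ intertwines $H$ with $\lambda^\beta+\sum_{j\in F}\omega(p_j)$. We therefore obtain the following.

I) $H$ has no singular continuous spectrum.

II) The scattering operator $\big((W_\beta^+)^*W_{\beta'}^-\big)_{\beta\beta'}$ is unitary. Hence the scattering matrix is unitary at almost every energy.

III) Completeness holds for electrons with spin and Fermi statistics, since $H$ commutes with permutations and does not act on spin.

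### 1.2. Extensions, earlier work and discussion

We prove the theorem for a larger class of potentials $V$, which includes extended nuclei of any charge (Condition 2.1).

Mourre estimates for classes of dispersive systems were obtained in [De1, Ge, Da]. Completeness results exist for dispersive charge transfer models [Zi], and for three particles with short-range forces under spectral assumptions [SW]. We know of no earlier proof of completeness for (1.1) with $N\ge2$.

The difficulty is that collisions conserve total momentum but not total velocity. The arguments of Graf [Gr], Yafaev [Ya] and Dereziński [De2] use that these two quantities are proportional.

We use observables linear in $p$, corrected by the Legendre transform $\ell(u)=1-\sqrt{1-u^2}$ of $\omega-1$. Let $u=x/t$ and $k=\nabla\ell$. Along a free classical orbit,

$$\frac{d}{dt}\big(u\cdot p-\ell(u)\big)=\frac{(v-u)\cdot(p-k(u))}t\ge0,\qquad \frac d{dt}\,t\big(u\cdot p-2\ell(u)\big)\ge\frac{(\omega-1)^2}{\omega}\ge0.\tag{1.3}$$

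Repulsive forces only improve both inequalities. The first one separates the escaping electrons from the slow ones. The expressions $u\cdot p-\ell$ and $u\cdot p-2\ell$ differ by a positive function of position alone. Together the inequalities therefore confine the slow electrons to a region where the field of the others is nearly constant.

Several ingredients are borrowed:

- The comparison of dynamics is that of Deift and Simon [DS].
- Flattening a convex vector field near a collision plane is Graf's idea [Gr].
- The use of repulsion as a positive commutator goes back to Lavine [La].
- The reduction to time-dependent Hamiltonians and the use of nonlinear functions of a radial momentum come from [De2]; see also [DG, Sk2].
- Estimate (3.10) is a relativistic form of the pseudoconformal estimate for repulsive forces.

Our proof needs the nuclei to be fixed, so that no bound cluster moves. It does not cover the general dispersive problem or no-pair Dirac operators. We also do not prove a statement at each fixed energy of the kind in [Sk2].

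## 2. Preliminaries

### 2.1. Hamiltonians, assumptions and notation

**Condition 2.1.** The potential $V$ is real, and:

1. $|V|\le\kappa_0\,\omega(p)+C$ as forms, for some $\kappa_0<1$.
2. Outside a ball $V$ is smooth, $\partial^\gamma V=\mathcal O(|x|^{-1-|\gamma|})$ for all $\gamma$, and $V+\nu/|x|=\mathcal O(|x|^{-2})$ for some $\nu\in\mathbb R$.

For point nuclei, 1 follows from Kato's inequality $|x|^{-1}\le\frac\pi2|p|$ and a partition of unity separating the nuclei.

We write $\|\cdot\|_s$ for the norm of the Sobolev space $\mathcal H^s$. We also put $\langle p\rangle=(1+\sum p_j^2)^{1/2}$, $\langle T\rangle_\psi=\langle\psi,T\psi\rangle$ and $w_{ij}=w(x_i-x_j)$.

For a form $T$, the notation $T=O(\mu)$ means that its norm from $\mathcal H^{1/2}$ to $\mathcal H^{-1/2}$ is at most $C\mu$. Likewise $T\ge O(\mu)$ means $T\ge-C\mu\langle p\rangle$. Kato's inequality gives $w_{ij}=O(1)$, so every $H_A$ has form domain $\mathcal H^{1/2}$.

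We often use that a family bounded in $\mathcal H^{1/2}$ and convergent in $\mathcal H^{-1/2}$ converges in $L^2$.

Fix a smooth, radially nonincreasing function $\theta$ on $\mathbb R^3$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\bar\theta=1-\theta$.

For disjoint sets $A,F$ of electrons, a *model Hamiltonian* is an operator

$$H(t)=H^0+I(t,x),\qquad H^0=H_A+T_F,\qquad T_F=\sum_{j\in F}\omega(p_j)+\sum_{i<j,\ i,j\in F}w_{ij}.$$

Here $I$ is real and smooth, and $|\partial_x^\gamma I|\le C_\gamma t^{-1-|\gamma|}$ for $t\ge t_0$. We enlarge $t_0$ whenever convenient. The operator $H$ is itself a model Hamiltonian.

The Dyson series defines a propagator $U(t)$ with $U(t_0)=1$. We call $\psi_t=U(t)\psi$ an *orbit*. Since $\|[H^0,I]\|\le Ct^{-2}$,

$$C^{-1}\|\psi\|_{1/2}\le\|\psi_t\|_{1/2}\le C\|\psi\|_{1/2}.\tag{2.1}$$

Two time-dependent vectors are *asymptotic* if their difference tends to zero as $t\to\infty$.

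Throughout, $u_j=x_j/t$ and $v_j=v(p_j)$. For $|u|<1$ let $k(u)=u/\sqrt{1-u^2}$, the inverse of the map $v$. For $|u|\le\sigma<1$, with $k=k(u)$ and $v=v(p)$,

$$\tfrac12|v-u|^2\le\omega(p)-\omega(k)-u\cdot(p-k)\le(v-u)\cdot(p-k),\tag{2.2}$$

$$(v-u)\cdot(p-k)\ge c_\sigma|p-k|^2/\omega(p).\tag{2.3}$$

The first line follows from $0\le\nabla^2\omega\le1$. For bounded $p$, (2.3) is strict convexity. For large $p$, its left-hand side is at least $(1-\sigma)|p|-C_\sigma$.

### 2.2. Symbols and Heisenberg derivatives

For $L\ge1$ let $S^m_L$ consist of symbols with $|\partial_x^\gamma\partial_p^{\gamma'}a|\le C_{\gamma\gamma'}L^{-|\gamma|}\langle p\rangle^m$, the constants being independent of $L$. Let $\operatorname{Op}$ denote Weyl quantization. We use the following facts from the semiclassical calculus with parameter $1/L$, see [Zw, Chapter 4].

- If $a\in S_L^m$, then $\operatorname{Op}(a):\mathcal H^s\to\mathcal H^{s-m}$ is uniformly bounded.
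- If also $a'\in S_L^{m'}$, then $\operatorname{Op}(a)\operatorname{Op}(a')-\operatorname{Op}(aa')\in L^{-1}\operatorname{Op}S_L^{m+m'}$.
- If $\nabla_xa\in S_L^m$, then $i[\omega(p_j),\operatorname{Op}(a)]-\operatorname{Op}(v_j\cdot\nabla_{x_j}a)\in L^{-1}\operatorname{Op}S_L^m$.
- (Sharp Gårding inequality.) If $0\le a\in S_L^1$, then $\operatorname{Op}(a)\ge O(L^{-1})$.

A *first order observable* is an operator $T=\operatorname{Op}(\sum_jY_j\cdot p_j+y)$ whose coefficients $Y_j(t,x)$ and $y(t,x)$ are real, smooth, and bounded with all derivatives. We require $Y_j=0$ near the singularities of $V(x_j)$. We also require $Y_i=Y_j$ on $\{x_i=x_j\}$ whenever $w_{ij}$ occurs in $H^0$.

The potentials contribute $-Y\cdot\nabla(\text{potential})$ to $\mathbf DT=\partial_tT+i[H(t),T]$. This function is bounded by $C(1+\sum w_{ij})$, so $\mathbf DT$ is a form on $\mathcal H^{1/2}$. For orbits in that space,

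$$\tfrac d{dt}\langle\zeta_t,T\psi_t\rangle=\langle\zeta_t,(\mathbf DT)\psi_t\rangle .\tag{2.4}$$

This identity is justified in Appendix A.

### 2.3. Localized orbits

Let $f\in C_c^\infty(\mathbb R)$, and let $\chi(x)$ satisfy $\nabla\chi\in L^{-1}S_L^0$. Then $\|[H^0,\chi]\|\le C/L$. By the Helffer–Sjöstrand formula, $[f(H^0),\chi]:L^2\to\mathcal H^{1/2}$ has norm at most $C/L$.

Apply this to a function equal to one on $\operatorname{supp}f$. For $\phi=f(H^0)\psi$ we get

$$\|\chi\phi\|_{1/2}\le C\|\chi\phi\|+CL^{-1}\|\psi\|.\tag{2.5}$$

A *localized orbit* is a family $\phi_t=f(H^0)U(t)\psi$ with $\psi\in C_c^\infty$. By (2.1), every orbit can be approximated in $L^2$ by localized orbits, uniformly in $t$. Since $[H^0,x]$ is bounded, the commutator bound above also gives

$$\|i\partial_t\phi_t-H(t)\phi_t\|_{1/2}\le Ct^{-2},\qquad\|x\phi_t\|\le Ct.\tag{2.6}$$

**Lemma 2.2.** *For every localized orbit there are $\sigma<1$ and a smooth function $\chi_+$, equal to one for $|u|\ge\sigma$, such that*

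$$\langle E_+\rangle_{\phi_t}\le Ct^{-1}\log t,\qquad E_+:=\sum_j\chi_+(u_j)\langle p\rangle\chi_+(u_j).$$

The proof is given in Appendix B.

## 3. Completeness for the relativistic $N$-body problem

**Theorem 3.1.** *The conclusions of Theorem 1.1 hold under Condition 2.1.*

We treat $t\to+\infty$. The other sign follows by complex conjugation.

### 3.1. A vector field and some $Q$-bounds

Fix $\sigma<1$. Choose a smooth concave function $\xi$ with $\xi(s)=s$ for $s\le\sigma$ and $\xi$ constant for $s\ge(1+\sigma)/2$. Put

$$X_0(u)=\xi(|u|)\frac u{|u|},\qquad X(t,x)=\bar\theta(x/\sqrt t)\,X_0(x/t),\qquad \ell(u)=\int_0^{|u|}\frac{\xi'(s)\,s}{\sqrt{1-s^2}}\,ds.$$

For $|u|\le\sigma$ this $\ell$ agrees with the function in (1.3). It is bounded, and $\ell(u)\ge c\min(1,|u|^2)$.

The field $X$ is radial, with a nonnegative and nondecreasing radial component. It is therefore the gradient of a convex function.

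For $D=A$ or $D=A\cup F$ we define

$$b=b_D=\sum_{j\in D}\operatorname{Op}\big(X(t,x_j)\cdot p_j-\ell(u_j)\big),\qquad b'=b-\sum_{j\in D}\ell(u_j).$$

Given $\chi\in C_c^\infty(\{0<|u|<\sigma\})$ with $0\le\chi\le1$, let

$$q_j=\chi(u_j)\,\omega(p_j)^{-1/2}\big(p_j-k(u_j)\big),\qquad Q_j=\operatorname{Op}(q_j),\qquad Q_{ij}=\chi(u_i)\chi(u_j)w_{ij}^{1/2}.$$

Sums over $ij$ run over the pairs in $D$ that interact in $H^0$. Below, $E_+$ is formed with any smooth $\chi_+$ equal to one for $|u|\ge\sigma$.

**Lemma 3.2.** *For every model Hamiltonian:*

1. $\mathbf Db\ge \frac ct\sum_jQ_j^*Q_j+\frac1t\sum_{ij}Q_{ij}^2+O(t^{-3/2})$.
2. $\mathbf D(tb')\ge-CE_++O(t^{-1/2})$.
3. $[b,\mathbf Db]=O(t^{-3/2})$ *and* $[b',\mathbf Db']=O(t^{-3/2})$.

*Proof.* We begin with the potentials. For large $t$ the field $X$ vanishes near the singularities of $V$. We have $|X\cdot\nabla V|\le Ct^{-3/2}$, and $I$ contributes $O(t^{-2})$. A pair contributes

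$$\alpha\,\frac{(X(t,x_i)-X(t,x_j))\cdot(x_i-x_j)}{|x_i-x_j|^3}\ge0.\tag{3.1}$$

This equals $w_{ij}/t$ when both electrons lie in $\{2\sqrt t\le|x|\le\sigma t\}$.

Up to $O(t^{-3/2})$, the rest of $\mathbf Db$ is a sum of one-particle operators with symbol

$$a=(\partial_t+v\cdot\nabla_x)(X\cdot p-\ell)\in t^{-1}S^1_{\sqrt t}.$$

For $|x|\le2\sqrt t$,

$$a=\omega^{-1}\,p\cdot(\nabla_xX)p+\mathcal O(t^{-3/2}\langle p\rangle),$$

and the first term is nonnegative.

For $|x|\ge2\sqrt t$ put $s=|u|$, and split vectors into components parallel and orthogonal to $u$. Then

$$t\,a=\xi'(s)(v_\parallel-s)\big(p_\parallel-|k(u)|\big)+\frac{\xi(s)}s\,v_\perp\cdot p_\perp\ \ge\ \xi'(s)\,(v-u)\cdot(p-k(u)).$$

Terms containing $\xi'$ are read as zero where $\xi'=0$. The inequality uses $\xi(s)/s\ge\xi'(s)$ and $v_\perp\cdot p_\perp\ge0$. Now (2.3) and the Gårding inequality give 1.

For 2, the corresponding symbol belongs to $S^1_{\sqrt t}$. It is at least $-Ct^{-1/2}\langle p\rangle$ for $|x|\le2\sqrt t$, as above, and at least $-C\langle p\rangle$ for $|u|\ge\sigma$. In the remaining region it equals

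$$v\cdot p-2\big(\ell(u)+\nabla\ell(u)\cdot(v-u)\big)\ \ge\ v\cdot p-2\big(1-\sqrt{1-v^2}\big)=\frac{(\omega-1)^2}\omega,$$

by the convexity of $1-\sqrt{1-u^2}$. The Gårding inequality and (3.1) give 2.

For 3, the one-particle symbols above, including the remainders, gain a factor $\langle p_j\rangle^{-1}$ with each $p_j$-derivative. Their commutators with $b$ and $b'$ therefore belong to $t^{-3/2}\operatorname{Op}S^1_{\sqrt t}$.

The fields $X$ and $(X\cdot\nabla)X$ have Lipschitz constants at most $Ct^{-1}$ and $Ct^{-3/2}$, respectively. Hence the second derivative of $w_{ij}$ along the flow is bounded by $Ct^{-3/2}w_{ij}$. The second derivatives of $V$ and $I$ are bounded by $Ct^{-3/2}$. ∎

Take $D=A\cup F$ and integrate assertion 1, using $b=O(1)$. Since $\sigma$ is arbitrary, we obtain for every $\chi\in C_c^\infty(\{0<|u|<1\})$ with $0\le\chi\le1$ the *$Q$-bound*

$$\int_{t_0}^\infty\Big(\sum_j\|Q_j\psi_t\|^2+\sum_{ij}\|Q_{ij}\psi_t\|^2\Big)\frac{dt}t\le C\|\psi\|_{1/2}^2.\tag{3.2}$$

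### 3.2. A partition of unity in velocity space

Call a real function $f(u_1,\dots,u_N)$ *admissible* if it has the following properties.

- It is smooth and bounded with all derivatives.
- $\nabla_jf$ vanishes unless $u_j$ lies in a fixed compact set $\mathcal K\subset\{0<|u|<1\}$.
- $\nabla_if=\nabla_jf$ on $\{u_i=u_j\}$.

**Lemma 3.3.** *Let $f$ be admissible. Let $\tilde H(t)$ be a model Hamiltonian whose potential agrees with that of $H$ on the support of $f(x/t)$. If each of $U_1,U_2$ is the propagator of $H$ or of $\tilde H(t)$, then $U_2(t)^*f(u)U_1(t)$ converges strongly.*

*Proof.* Put $k_j=k(u_j)$ and

$$Y_j=\nabla^2\omega(k_j)\nabla_jf,\qquad T=\operatorname{Op}\Big(f(u)+\sum_jY_j\cdot(p_j-k_j)\Big).$$

This is a first order observable. We compute $\mathbf DT$ with $\tilde H(t)$.

Since $\nabla k(u_j)=\nabla^2\omega(k_j)^{-1}$, the terms arising from differentiating $f$ and $k_j$ cancel. We get

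$$\mathbf DT=\frac1t\sum_{i,j}\operatorname{Op}\Big(\big((v_i-u_i)\cdot\nabla_i\big)Y_j\cdot(p_j-k_j)\Big)-\sum_{ij}(Y_i-Y_j)\cdot(\nabla w)(x_i-x_j)+O(t^{-2}).\tag{3.3}$$

Choose $\chi=1$ near $\mathcal K$. For $u_j$ near $\mathcal K$,

$$v_j-u_j=m_jq_j,\qquad p_j-k_j=\omega(p_j)^{1/2}q_j,\qquad\omega(p_j)^{1/2}=\omega(k_j)^{1/2}+m_j'\cdot q_j,$$

with coefficients $m_j,m_j'$ in $S^0_t$. These identities follow by writing out $v(p)-v(k)$ and $\omega(p)^{1/2}-\omega(k)^{1/2}$.

The derivative $\nabla_iY_j$ vanishes unless $u_i,u_j\in\mathcal K$. So the symbol in (3.3) is a quadratic form in $q_1,\dots,q_N$ with coefficients in $S_t^0$.

Each pair term in (3.3) is bounded by $Cw_{ij}/t$, and vanishes unless $u_i$ or $u_j$ lies in $\mathcal K$. It is therefore bounded by $Ct^{-1}Q_{ij}^2+Ct^{-2}$. Consequently

$$|\langle\zeta,(\mathbf DT)\psi\rangle|\le\frac Ct\Big(\sum\|Q\zeta\|\Big)\Big(\sum\|Q\psi\|\Big)+\frac C{t^2}\|\zeta\|_{1/2}\|\psi\|_{1/2},$$

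where $Q$ runs over the $Q_j$ and $Q_{ij}$.

The two potentials agree where the coefficients of $T$ are supported. Thus (2.4), and (3.2) for both dynamics, show that $U_2^*TU_1\psi$ converges in $\mathcal H^{-1/2}$ for $\psi\in\mathcal H^{1/2}$.

It remains to remove the correction to $f$. Let $z(t)=U_2^*f(u)U_1\psi$ and $\psi_t=U_1(t)\psi$. By the factorizations above,

$$t\|z'(t)\|+\|(T-f(u))\psi_t\|_{-1/2}\le C\sum_j\|Q_j\psi_t\|+C/t .$$

By (3.2), the integral of the right-hand side over $[s,2s]$ with respect to $dt/t$ tends to zero as $s\to\infty$. So the oscillation of $z$ on $[s,2s]$ tends to zero, and so does the mean distance from $z$ to $U_2^*TU_1\psi$ in $\mathcal H^{-1/2}$.

Hence $z(t)$ converges in $\mathcal H^{-1/2}$, and by (2.1) also in $L^2$. Density completes the proof. ∎

We call an orbit *slow* if $1_{\{|u_j|\ge\eta\}}\psi_t\to0$ for all $j\in A$ and $\eta>0$. It is *of type $(A,\epsilon)$* if, in addition, $1_{\{|u_j|<\epsilon\}}\psi_t\to0$ for all $j\in F$.

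For $0<\epsilon<1/2$ and $F=\{1,\dots,N\}\setminus A$, let $\tilde H_{A,\epsilon}(t)=H_A+T_F+I$ with

$$I=\sum_{j\in F}\Big(\bar\theta(8u_j/\epsilon)V(x_j)+\sum_{i\in A}\bar\theta\big(8(u_i-u_j)/\epsilon\big)w_{ij}\Big).\tag{3.4}$$

**Proposition 3.4.**

1. *The states whose $H$-orbit is of type $(A,\epsilon)$ for some $A$ and $\epsilon$ span a dense subspace.*
2. *An orbit of type $(A,\epsilon)$ of either $H$ or $\tilde H_{A,\epsilon}(t)$ is asymptotic to an orbit of the other.*

*Proof.* For $\eta\le\epsilon/4$ the functions

$$f^A_{\eta,\epsilon}=\prod_{j\in A}\theta(u_j/\eta)\prod_{j\in F}\bar\theta(u_j/\epsilon),\qquad n_\epsilon=\sum_j\theta(u_j/\epsilon)$$

are admissible. For admissible $f$ write $f^+$ for the strong limit of $e^{itH}f(u)e^{-itH}$.

As $\eta\downarrow0$, the operators $(f^A_{\eta,\epsilon})^+$ decrease to a limit $P_{A,\epsilon}$. Its range consists of states of type $(A,\epsilon)$. Moreover

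$$0\le1-\sum_Af^A_{\eta,\epsilon}\le n_\epsilon-n_\eta.$$

The operators $n_\epsilon^+$ are monotone in $\epsilon$, so they converge strongly as $\epsilon\downarrow0$. Hence $\sum_AP_{A,\epsilon}\to1$ strongly, which proves 1.

For 2 take $f=f^A_{\epsilon/8,\epsilon/2}$. The cutoffs in (3.4) equal one on its support, and $f(u)\psi_t$ is asymptotic to $\psi_t$. Now apply Lemma 3.3. ∎

### 3.3. Decoupling of the slow electrons

Fix a smooth function $G$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $G'=-g^2$ and $g\in C_c^\infty(\mathbb R)$. Put $G_-(\lambda)=G(\lambda+3)$ and $g_-(\lambda)=g(\lambda+3)$.

Let $\Gamma=\kappa(t)b$ or $\Gamma=\kappa(t)b'$, where $\kappa$ is smooth and $0<\kappa(t)\le t^{1/8}$. Lemma A.1 shows that these functions of $\Gamma$ are uniformly bounded on $\mathcal H^{\pm1/2}$, and that

$$\mathbf DG(\Gamma)=-g(\Gamma)(\mathbf D\Gamma)g(\Gamma)+O(t^{-5/4}).\tag{3.5}$$

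The same formula holds with $G_-$ and $g_-$.

The functions $\tilde G=1-G$ and $\tilde G=G_-$ vanish near zero. Applying Lemma A.1 to $\tilde G(\lambda)/\lambda$ gives

$$\langle\tilde G(\Gamma)\rangle_\phi\le C\|\phi\|_{1/2}\|\Gamma\phi\|_{-1/2}.\tag{3.6}$$

**Proposition 3.5.** *Let $H(t)=H^0+I$ and $H'(t)=H^0+I'$ be model Hamiltonians with $I=I'$ on $\{x_A=0\}$. Every slow orbit $\psi_t$ of $H(t)$ is asymptotic to an orbit of $H'(t)$.*

*Proof.* Let $\phi_t$ be a localized orbit of $H(t)$, and take $\sigma$ from Lemma 2.2. Put

$$b=b_A,\qquad J(t)=G(t^{1/8}b),\qquad\ell_A=\sum_{j\in A}\ell(u_j).$$

**I** (the operator $J$ retains the slow orbit). We show that $(1-J)\psi_t\to0$.

Let $\zeta_t$ be an orbit in $\mathcal H^{1/2}$ at distance $\delta$ from $\psi_t$. Fix $s$, and use $\Gamma=s^{1/8}b(t)$ for $t\ge s$. By (3.5) and Lemma 3.2, $\mathbf D(1-G(\Gamma))\ge O(t^{-5/4})$. Therefore

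$$\langle1-J(s)\rangle_{\zeta_s}\le\liminf_{t\to\infty}\langle1-G(s^{1/8}b(t))\rangle_{\zeta_t}+Cs^{-1/4}\|\zeta\|_{1/2}^2.\tag{3.7}$$

Let $\Theta=\prod_{j\in A}\theta(u_j/\eta)$. Slowness gives $\limsup_t\|(1-\Theta)\zeta_t\|\le\delta$.

The coefficients of $b$ are $\mathcal O(\eta)$ on the support of $\Theta$. Hence

$$\limsup_t\|b\,\Theta\zeta_t\|_{-1/2}\le C\eta\|\zeta\|_{1/2}.$$

Apply (3.6) to $\Theta\zeta_t$ and let $\eta\to0$. The lower limit in (3.7) is then seen to be at most $\delta^2$. Now let $s\to\infty$ and then $\delta\to0$. The claim follows because $0\le J\le1$.

**II** (confinement). We show that

$$\|\ell_A^{1/2}J\phi_t\|\le Ct^{-1/16}.\tag{3.8}$$

Fix a large $T$, and use $\Gamma=T^{-7/8}\,t\,b'(t)$ for $\sqrt T\le t\le T$. By (3.6), $\langle G_-(\Gamma)\rangle_{\phi_t}\le CT^{-3/8}$ at $t=\sqrt T$.

The commutator $[\Gamma,\chi_+(u_j)]$ has norm at most $Ct^{-7/8}$ on $\mathcal H^{1/2}$. So Lemmas A.1 and 2.2 give

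$$\langle E_+\rangle_{g_-(\Gamma)\phi_t}\le Ct^{-1}\log t.$$

By (3.5), Lemma 3.2 and (2.6),

$$\tfrac d{dt}\langle G_-(\Gamma)\rangle_{\phi_t}\le CT^{-7/8}t^{-1/2}+Ct^{-5/4}.$$

Integrate up to $T$, and then rename $T$ as $t$. With $\Gamma'=t^{1/8}b'$ we obtain

$$\|G_-(\Gamma')\phi_t\|^2\le Ct^{-1/8}.\tag{3.9}$$

Now let $\Gamma=t^{1/8}b$, $K=1-G_-(\Gamma')$ and $\phi'=JK\phi_t$. Since $\Gamma-\Gamma'=t^{1/8}\ell_A$, the commutator $[\Gamma,\Gamma']$ is a multiplication operator of norm at most $Ct^{-3/4}$ on $\mathcal H^{1/2}$. Two applications of Lemma A.1 give the same bound for $[J,K]$.

We have $J\Gamma J\le2$ and $-K\Gamma'K\le2$. Also $\Gamma'=O(t^{1/8})$. Therefore

$$t^{1/8}\langle\ell_A\rangle_{\phi'}=\langle\Gamma\rangle_{JK\phi_t}-\langle\Gamma'\rangle_{KJ\phi_t}+\mathcal O(t^{-5/8})\le C.$$

By (3.9), $\|J\phi_t-\phi'\|\le Ct^{-1/16}$. Since $\ell_A$ is bounded, (3.8) follows.

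**III** (comparison). With $\Gamma=t^{1/8}b$, formula (3.5) gives $\mathbf DJ=-P+O(t^{-5/4})$, where

$$P=g(\Gamma)\Big(t^{1/8}\mathbf Db+Ct^{-11/8}\langle p\rangle+\frac{\Gamma}{8t}\Big)g(\Gamma).$$

For large $C$ this form is nonnegative, by Lemma 3.2 and because $\operatorname{supp}g\subseteq[1,2]$.

Replacing $I$ by $I'$ changes $\mathbf Db$ only by $O(t^{-2})$. Since $J$ is bounded, it follows that

$$\int\langle P\rangle_{\phi_t}dt<\infty,\qquad\int\langle P\rangle_{\zeta_t}dt\le C\|\zeta\|_{1/2}^2\quad\text{for }\zeta_t=U'(t)\zeta.$$

Moreover $|I-I'|\le Ct^{-1}\min(1,|u_A|)\le Ct^{-1}\ell_A^{1/2}$. So by (2.6) and (3.8),

$$\Big|\tfrac d{dt}\langle\zeta_t,J\phi_t\rangle\Big|\le\langle P\rangle_{\zeta_t}^{1/2}\langle P\rangle_{\phi_t}^{1/2}+Ct^{-17/16}\|\zeta\|_{1/2}.$$

Thus $U'(t)^*J\phi_t$ converges in $\mathcal H^{-1/2}$, and hence in $L^2$. By step I,

$$\limsup_t\|\psi_t-J\phi_t\|\le\sup_t\|\psi_t-\phi_t\|.$$

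The right-hand side can be made arbitrarily small. Therefore $U'(t)^*\psi_t$ converges. ∎

### 3.4. Slow states are bound

**Proposition 3.6.** *If $\psi_t=e^{-itH_A}\psi$ is slow, then $\psi\in\mathcal H_{\rm pp}(H_A)$.*

*Proof.* The slow states form a closed subspace invariant under $e^{-isH_A}$ for all $s$. We may therefore assume that $\psi$ has a continuous, compactly supported spectral measure, and must prove that $\psi=0$.

Write $\operatorname{Av}h=\limsup_{T\to\infty}T^{-1}\int_0^Th(t)\,dt$. Fix $D\subseteq A$, let $D'=A\setminus D$ and $n=|D'|$, and put

$$\chi_R=\prod_{j\in D'}\bar\theta(x_j/2R),\qquad E=T_{D'}-n\ge0.$$

**I** (distant electrons have little energy). We claim that $\operatorname{Av}\langle E\rangle_{\chi_R\psi_t}\le C/R$ for large $R$.

Take $X_0$ with $\sigma=1/2$, and set

$$Y(x)=\eta T\,\bar\theta(x/R)X_0(x/\eta T),\qquad B=\sum_{j\in A}\operatorname{Op}(Y(x_j)\cdot p_j)=O(\eta T).$$

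The field $Y$ is the gradient of a convex function, and $Y=x$ for $2R\le|x|\le\eta T/2$. As in Lemma 3.2, using $p^2/\omega\ge\omega-1$, we get

$$i[H_A,B]\ge\chi_RE\chi_R-C\sum_j\tilde\chi_j\langle p\rangle\tilde\chi_j+O(R^{-1}),\qquad\tilde\chi_j=\bar\theta(4x_j/\eta T).$$

Average this over $[0,T]$. The left-hand side is at most $C\eta$. The terms with $\tilde\chi_j$ vanish as $T\to\infty$, by slowness and (2.5). Letting $\eta\to0$ proves the claim.

**II** (the nearby electrons evolve autonomously). For $\varphi\in L^2(\mathbb R^{3|D|})$ let $\varphi^*\psi\in L^2(\mathbb R^{3n})$ denote the partial inner product. Put $\varphi_s=e^{is(H_D+n)}\varphi$.

Write $h\approx0$ if $\lim_{R\to\infty}\operatorname{Av}\|h\|^2=0$. We claim that, locally uniformly in $s$,

$$\chi_R\varphi^*\psi_{t+s}-\chi_R\varphi_s^*\psi_t\approx0.$$

We may take $\varphi\in\mathcal H^{1/2}$. By Duhamel's formula it suffices to estimate

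$$\langle\varphi_{s'}\otimes\chi_Rh,(H_A-H_D-n)\psi_{t+s-s'}\rangle,\qquad\|h\|_{1/2}\le1,\quad|s'|\le|s|.$$

There are three kinds of terms.

- The term $E$ contributes at most $C\langle E\rangle^{1/2}_{\chi_R\psi_{t+s-s'}}+C/R$.
- The terms $V(x_j)$ with $j\in D'$ contribute at most $C/R$.
- For $i\in D$ and $j\in D'$, Kato's inequality in the variable $x_j$ gives
$$\langle w_{ij}\rangle_{\varphi_{s'}\otimes\chi_Rh}\le C/R+C\|1_{\{|x_i|\ge R\}}\varphi_{s'}\|^2.$$
This tends to zero uniformly in $s'$ and $h$.

By step I and the Cauchy–Schwarz inequality, the claim holds in $\mathcal H^{-1/2}$. It then holds in $L^2$ by interpolation.

**III** (averaging). We show that $\chi_R\varphi^*\psi_t\approx0$ for every $\varphi$.

Suppose first that $H_D\varphi=\lambda\varphi$. By step II we may replace $\psi_t$ by

$$\tau^{-1}\int_0^\tau e^{-is(H_A-\lambda-n)}\psi_t\,ds.$$

The norm of this vector is independent of $t$. It tends to zero as $\tau\to\infty$, because $\psi$ has a continuous spectral measure.

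Suppose next that $\varphi$ lies in the continuous subspace of $H_D$. Step II and the translation invariance of $\operatorname{Av}$ give

$$\limsup_R\operatorname{Av}\|\chi_R\varphi^*\psi_t\|^2\le\Big\|\tau^{-1}\int_0^\tau|\varphi_s\rangle\langle\varphi_s|\,ds\Big\|\,\|\psi\|^2.$$

The squared Hilbert–Schmidt norm of this operator is $\tau^{-2}\iint|\langle\varphi_s,\varphi_{s'}\rangle|^2\,ds\,ds'$. It tends to zero by Wiener's theorem.

Linearity and density now give the assertion for all $\varphi$. The operator $\prod_{j\in D}\theta(x_j/R_0)\langle p_D\rangle^{-1/2}$ is compact. Hence, for every fixed $R_0$ and every $D$,

$$\prod_{j\in D}\theta(x_j/R_0)\,\chi_R\psi_t\approx0.$$

**IV** (conclusion). Choose $T_m\to\infty$ so that the averages over $[0,T_m]$ of $\sum_j\|1_{\{|x_j|\le R\}}\psi_t\|^2$ converge for every integer $R$. Their limit $M(R)$ is bounded and nondecreasing.

If no electron has $R_0<|x_j|\le4R$, then $\prod_{j\in D}\theta(x_j/R_0)\chi_R=1$ for some $D$. Letting $R\to\infty$ and using step III, we get

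$$\|\psi\|^2\le M(\infty)-M(R_0).$$

Now let $R_0\to\infty$. ∎

### 3.5. The escaping electrons

Setting $x_A=0$ in (3.4) gives a model Hamiltonian for the electrons in $F$ alone:

$$H_F(t)=T_F+\sum_{j\in F}\bar\theta(8u_j/\epsilon)\big(V(x_j)+|A|\,w(x_j)\big).$$

Let $\Omega=\{u:\epsilon/2<|u_j|<1,\ u_i\ne u_j\text{ for }i\ne j\}$. On $\Omega$ the total potential equals $t^{-1}\mathcal V_F(u)+\mathcal O(t^{-2})$.

**Proposition 3.7.**

1. *Let $\psi_t$ be an orbit of $H_F(t)$ with $1_{\{|u_j|<\epsilon\}}\psi_t\to0$ for all $j$. Then it is asymptotic to $e^{-iS_F(t,p)}h$ for some $h$.*
2. *If $\hat h\in C_c^\infty$ and $v(\operatorname{supp}\hat h)\subset\Omega$, then $e^{-iS_F(t,p)}h$ is asymptotic to an orbit of $H_F(t)$.*

*Proof.* Let $\phi_t$ be a localized orbit, and take $\sigma$ from Lemma 2.2. Put $\Delta_j=\theta(u_j/3)(v_j-u_j)$.

**I** (a decay estimate). We show that

$$\sum_j\|\Delta_j\phi_t\|^2+\sum_{i<j}\langle w_{ij}\rangle_{\phi_t}\le Ct^{-4/5}.\tag{3.10}$$

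Let

$$b^0=\sum_j\operatorname{Op}\big(X_0(u_j)\cdot p_j-\ell(u_j)\big),\qquad\Phi=T_F-|F|-b^0.$$

For $|u|\le\sigma$ the one-particle symbol of $\Phi$ is the middle expression in (2.2). All symbols now belong to $S_t^1$, so the Gårding inequality gives

$$\Phi\ge c\sum_j\Delta_j^*\Delta_j+\sum_{i<j}w_{ij}-CE_++O(t^{-1}).$$

Next, $\mathbf D(t\Phi)=\Phi-t\,\mathbf Db^0+O(t^{-1})$. For $|u|\le\sigma$ its one-particle symbol is

$$\omega(p)-\omega(k)-u\cdot(p-k)-(v-u)\cdot(p-k)\le0,$$

again by (2.2).

By (3.1) with $X_0$ in place of $X$, the pair terms cancel exactly when $|u_i|,|u_j|\le\sigma$. Elsewhere they are at most $w_{ij}\le(\chi_+(u_i)^2+\chi_+(u_j)^2)w_{ij}$. Hence

$$\mathbf D(t\Phi)\le CE_++Ct^{-1}\langle p\rangle.$$

Lemma 2.2 and (2.6) give $t\langle\Phi\rangle_{\phi_t}\le C\log^2t$. This proves (3.10).

**II** (the limiting velocities are distinct). Let $\chi_\eta=\theta((u_i-u_j)/\eta)\theta(u_i)$ for small $\eta$. By (3.10) and (2.6),

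$$\tfrac d{dt}\|\chi_\eta\phi_t\|\le C\eta^{-1}t^{-7/5}+C\eta^{-2}t^{-2},$$

$$\|\chi_\eta\phi_s\|^2\le C\eta s\langle w_{ij}\rangle_{\phi_s}\le C\eta s^{1/5}.$$

Integrating from $s=\eta^{-3}$ gives

$$\limsup_t\|\chi_\eta\phi_t\|\le C\eta^{1/5}.\tag{3.11}$$

**III** (the Dollard limit). Let $a(u,v)$ be smooth, supported where all $|u_j|\le3$, and zero for $v=u$. Taylor's formula and the symbol calculus give

$$\|\operatorname{Op}(a(u,v(p)))\phi\|\le C\sum_j\|\Delta_j\phi\|+Ct^{-1}\|\phi\|.\tag{3.12}$$

Choose real $\chi,\tilde\chi\in C_c^\infty(\Omega)$ with $\tilde\chi=1$ near $\operatorname{supp}\chi$, and put $M=\tilde\chi(v)\chi(u)$. Up to an error of operator norm $\mathcal O(t^{-2})$,

$$\partial_tM+i(\partial_tS_F)M-iMH_F(t)=t^{-1}\operatorname{Op}\Big(\tilde\chi(v)\big[\nabla\chi(u)\cdot(v-u)+i(\mathcal V_F(v)-\mathcal V_F(u))\chi(u)\big]\Big).\tag{3.13}$$

The symbol on the right vanishes for $v=u$. By (3.10) and (3.12), the derivative of $e^{iS_F}M\phi_t$ is therefore $\mathcal O(t^{-7/5})$. For the same reason $(M-\chi(u))\phi_t\to0$. Hence $e^{iS_F}\chi(u)\phi_t$ converges.

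For $\psi_t$ as in 1, first choose $\phi_t$ close to it. By Lemma 2.2, (3.11) and the hypothesis on $\psi_t$, we can then choose $\chi$ so that $\limsup_t\|\psi_t-\chi(u)\phi_t\|$ is as small as we wish. Thus $e^{iS_F}\psi_t$ converges, which proves 1.

For 2 let $h_t=e^{-iS_F}h$, and choose $\chi=1$ near $v(\operatorname{supp}\hat h)$. Differentiation in momentum space gives $\|(u_j-v_j)h_t\|\le Ct^{-1}\log t$. Hence $M^*h_t-h_t\to0$.

The adjoint of (3.13), together with (3.12), shows that $U(t)^*M^*h_t$ has an integrable derivative. This proves 2. ∎

### 3.6. Completing the proof of Theorem 3.1

*Existence.* Fix a channel $\beta$. Take $\hat h\in C_c^\infty$ supported where the velocities are nonzero and mutually distinct. Such $h$ are dense. For small $\epsilon$ the family

$$\varphi^\beta\otimes e^{-i(S_F+\lambda^\beta t)}h$$

has the localization properties that define type $(A,\epsilon)$. These properties pass to asymptotic families.

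By Proposition 3.7 this family is asymptotic to an orbit of $H_A+H_F(t)$. By Proposition 3.5 it is then asymptotic to an orbit of $\tilde H_{A,\epsilon}(t)$, and by Proposition 3.4 to an orbit of $H$. So $W_\beta^+$ exists and is isometric.

*Orthogonality.* Channels with the same $A$ have orthogonal eigenvectors. If the sets $A$ differ, then some $u_j$ tends to zero in one channel and stays away from zero in the other, on the dense sets just used. The same argument gives orthogonality to the eigenvectors of $H$.

*Completeness.* By Proposition 3.4 it suffices to consider $\psi$ whose $H$-orbit is of type $(A,\epsilon)$. If $F=\emptyset$, then $\psi\in\mathcal H_{\rm pp}(H)$ by Proposition 3.6.

Otherwise, Propositions 3.4 and 3.5 show that $e^{-itH}\psi$ is asymptotic to

$$\big(e^{-itH_A}\otimes U_F(t)\big)\psi^0$$

for some $\psi^0$, where $U_F$ is the propagator of $H_F(t)$. This orbit is again of type $(A,\epsilon)$.

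Expand $\psi^0$ in an orthonormal basis of the second factor. Each component is slow for $H_A$, so Proposition 3.6 gives

$$\psi^0=\sum_\beta\varphi^\beta\otimes\psi_\beta,$$

where the sum runs over the channels with this $A$.

Each orbit $U_F(t)\psi_\beta$ satisfies the hypothesis of Proposition 3.7. It is therefore asymptotic to some $e^{-iS_F}h_\beta$, with $\|h_\beta\|=\|\psi_\beta\|$. We conclude that $\psi=\sum_\beta W_\beta^+h_\beta$. ∎

## Appendix A. Functions of first order observables

Let $T$ be a first order observable. The operator $e^{isT}$ is composition with the flow of its vector field, multiplied by a smooth factor. It preserves $C_c^\infty$ and is bounded on $\mathcal H^r$ for $|r|\le1$.

Since $\nabla w$ is locally integrable, differentiation on $C_c^\infty$ gives

$$\mathbf De^{isT}=i\int_0^se^{i(s-s')T}(\mathbf DT)e^{is'T}\,ds'.\tag{A.1}$$

This extends to an identity of forms on $\mathcal H^{1/2}$.

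Orbits in $\mathcal H^{1/2}$ are continuously differentiable in $\mathcal H^{-1/2}$. Therefore (2.4) holds with $(e^{isT}-1)/is$ in place of $T$. Letting $s\to0$ in its integrated form proves (2.4).

The same argument applies to two Hamiltonians whose potentials agree on the support of the coefficients of $T$.

**Lemma A.1.** *Let $\Gamma=\kappa b$ or $\kappa b'$, with $0<\kappa(t)\le t^{1/8}$. Let $G$ be smooth and bounded, with $|G^{(m)}(\lambda)|\le C_m(1+|\lambda|)^{-2}$ for $m\ge1$. Then the following hold uniformly in $t$ and $\kappa$.*

1. *$G(\Gamma)$ is bounded on $\mathcal H^r$ for $|r|\le1$.*
2. *$\|[G(\Gamma),T]\|\le C\|[\Gamma,T]\|$. Here both norms are taken on $\mathcal H^{1/2}$, or both from $\mathcal H^{1/2}$ to $\mathcal H^{-1/2}$.*
3. *If $G'=-g^2$ with $g\in C_c^\infty$, then (3.5) holds.*

*Proof.* We first show that, for some $m$,

$$\|e^{is\Gamma}\|_{\mathcal H^r\to\mathcal H^r}\le C(1+|s|)^m,\qquad|r|\le1.\tag{A.2}$$

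For each electron the flow is radial. It solves $\dot\rho=a(\rho)$, where $0\le a\le\kappa$, $a=0$ for $\rho\le\sqrt t$, and $|a''|\le C\kappa t^{-3/2}$.

Nonnegativity of $a$ implies $|a'|^2\le2\|a''\|_\infty a$. Along a nonconstant trajectory, therefore,

$$\Big|\tfrac d{ds}a^{-1/2}\Big|\le C\kappa^{1/2}t^{-3/4}.$$

It follows that

$$\frac{\partial\rho_s}{\partial\rho_0}=\frac{a(\rho_s)}{a(\rho_0)}\le C(1+|s|)^2,\qquad\frac{\rho_s}{\rho_0}\le1+|s|.$$

So the derivative of the flow is polynomially bounded.

The multiplying factor in $e^{is\Gamma}$ is the exponential of an integral along the flow, whose integrand has a uniformly bounded gradient. Its logarithmic gradient is thus polynomially bounded as well. This proves (A.2) for $r=1$. Duality and interpolation give the other cases.

Write $G'(\lambda)=\int e^{is\lambda}\gamma(s)\,ds$, where $\gamma$ is bounded and rapidly decreasing. Then

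$$[T,G(\Gamma)]=\int\frac{\gamma(s)}s\int_0^se^{i(s-s')\Gamma}[T,\Gamma]e^{is'\Gamma}\,ds'\,ds.\tag{A.3}$$

Together with (A.2) this proves 2. Taking $T=p_j$ proves 1 for $r=1$, and hence for all $|r|\le1$.

By (A.1), formula (A.3) also holds with $\mathbf D$ in place of $[T,\cdot\,]$. Lemma 3.2 gives

$$[\Gamma,\mathbf D\Gamma]=O(\kappa^2t^{-3/2})=O(t^{-5/4}).$$

Moving $\mathbf D\Gamma$ through $e^{is'\Gamma}$ therefore yields $\mathbf DG(\Gamma)=G'(\Gamma)\mathbf D\Gamma+O(t^{-5/4})$. Finally move one factor $g(\Gamma)$ to the right, using 2. ∎

## Appendix B. A maximal velocity bound

We prove Lemma 2.2. Let $\phi_t=f(H^0)U(t)\psi$, and choose $\tilde f\in C_c^\infty(\mathbb R)$ with $0\le\tilde f\le1$ and $\tilde f=1$ on $\operatorname{supp}f$.

On the range of $\tilde f(H^0)$ we have $\langle\omega(p_j)\rangle_\phi\le M\|\phi\|^2$ for some $M$. Since $v^2=1-\omega^{-2}$, Jensen's inequality gives there

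$$\|v_j\phi\|\le\sigma_0\|\phi\|,\qquad\sigma_0=\sqrt{1-M^{-2}}.$$

Fix $\sigma_0<\sigma_1<\sigma_2<\sigma<1$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ below $\sigma_1$ and $\chi=1$ above $\sigma_2$. Put

$$h(u)=\int_0^{|u|}\chi(s)^2\,ds.$$

Then $h\le(|u|-\sigma_1)\chi^2$. With $\chi=\chi(|u_j|)$ and $\hat u_j=u_j/|u_j|$,

$$\mathbf D\big(t\,h(u_j)\big)=h-|u_j|\chi^2+\operatorname{Re}\big(\chi\,\hat u_j\cdot v_j\,\chi\big)+O(t^{-1}).$$

Commuting $\tilde f(H^0)$ through $\chi$ gives $\|v_j\chi\phi_t\|\le\sigma_0\|\chi\phi_t\|+C/t$. Hence, by (2.6),

$$\tfrac d{dt}\,t\langle h(u_j)\rangle_{\phi_t}\le-(\sigma_1-\sigma_0)\|\chi\phi_t\|^2+C/t.$$

So $\langle h(u_j)\rangle_{\phi_t}\le Ct^{-1}\log t$.

Choose $\chi_+$ supported in $\{|u|\ge\sigma_2\}$ and equal to one for $|u|\ge\sigma$. Then $\chi_+^2\le Ch$, and (2.5) completes the proof. ∎

## References

[Da] M. Damak, *On the spectral theory of dispersive N-body Hamiltonians*, J. Math. Phys. 40 (1999).

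[De1] J. Dereziński, *The Mourre estimate for dispersive N-body Schrödinger operators*, Trans. Amer. Math. Soc. 317 (1990).

[De2] J. Dereziński, *Asymptotic completeness of long-range N-body quantum systems*, Ann. of Math. 138 (1993).

[DG] J. Dereziński, C. Gérard, *Scattering theory of classical and quantum N-particle systems*, Springer, 1997.

[Do] J. D. Dollard, *Asymptotic convergence and the Coulomb interaction*, J. Math. Phys. 5 (1964).

[DS] P. Deift, B. Simon, *A time-dependent approach to the completeness of multiparticle quantum systems*, Comm. Pure Appl. Math. 30 (1977).

[En] V. Enss, *Long-range scattering of two- and three-body quantum systems*, Journées Équations aux dérivées partielles (1989).

[Ge] C. Gérard, *The Mourre estimate for regular dispersive systems*, Ann. Inst. H. Poincaré Phys. Théor. 54 (1991).

[Gr] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).

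[He] I. Herbst, *Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$*, Comm. Math. Phys. 53 (1977).

[La] R. Lavine, *Completeness of the wave operators in the repulsive N-body problem*, J. Math. Phys. 14 (1973).

[LY] E. H. Lieb, H.-T. Yau, *The stability and instability of relativistic matter*, Comm. Math. Phys. 118 (1988).

[Sk1] E. Skibsted, *Stationary scattering theory, the N-body long-range case*, arXiv:2111.13077.

[Sk2] E. Skibsted, *Green functions and completeness; the 3-body problem revisited*, arXiv:2205.15028.

[SS] I. M. Sigal, A. Soffer, *Asymptotic completeness of N-particle long-range scattering*, J. Amer. Math. Soc. 7 (1994).

[SW] A. Soffer, X. Wu, *The three-quasi-particle scattering problem: asymptotic completeness for short-range systems*, preprint, 2023.

[Ya] D. Yafaev, *Radiation conditions and scattering theory for N-particle Hamiltonians*, Comm. Math. Phys. 154 (1993).

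[Zi] L. Zieliński, *Asymptotic completeness for multiparticle dispersive charge transfer models*, J. Funct. Anal. 150 (1997).

[Zw] M. Zworski, *Semiclassical analysis*, Amer. Math. Soc., 2012.
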